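\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\PP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BC}{\operatorname{BC}}
\newcommand{\AI}{\operatorname{AI}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gal}{\operatorname{Gal}}
\title[Induction and base change by cohomological probes]{Automorphic induction and base change along solvable totally real extensions by cohomological probes}
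\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that automorphic induction and base change exist for every cuspidal representation of $\GL_m$, in every rank, along every extension of totally real fields whose Galois closure is solvable. The extension need not be normal, and the representation need not be algebraic or self-dual. In particular, Maass forms are included. The main tool is a converse theorem for $\GL_n$ whose only twists are regular algebraic self-dual representations of $\GL_{2n}$ with one fixed archimedean component. Galois representations give the base change of these twists, and the converse theorem then transfers arbitrary cusp forms. As a consequence, the mixed Euler product of two cusp forms over unrelated solvable totally real or CM fields is a Rankin--Selberg $L$-function and satisfies a prime number theorem. For nonsolvable extensions, the argument reduces automorphic induction, and the even icosahedral case of Artin's conjecture, to base change for regular algebraic self-dual representations.
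\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix an extension $E/F$ of number fields, of degree $d$. Functoriality predicts two transfers along it. A unitary cuspidal representation $\Pi$ of $\GL_m(\A_E)$ should have an automorphic induction $\AI\Pi$ on $\GL_{dm}(\A_F)$, and a unitary cuspidal representation $\pi$ of $\GL_m(\A_F)$ should have a base change $\BC\pi$ on $\GL_m(\A_E)$. Their Satake classes are prescribed by
\begin{equation}\label{in:def}
\det(1-zA_{\AI\Pi,v})=\prod_{w\mid v}\det(1-z^{f_w}A_{\Pi,w}),\qquad A_{\BC\pi,w}=A_{\pi,v}^{f_w},
\end{equation}
where $f_w$ is the residue degree of $w$ over $v$. We say that a transfer \emph{exists} if an isobaric sum of unitary cuspidal representations satisfies \eqref{in:def} at almost all places.

Ye \cite{Ye} tests the polynomials in \eqref{in:def} against auxiliary $L$-functions, called probes, by means of zero correlations. He names the recovery of automorphic induction as the long-term goal, and asks for a prime number theorem for two representations over different fields. We obtain both for solvable totally real fields, using a family of probes of large rank.

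\begin{theorem}[Solvable induction and base change]\label{in:main}
Let $E/F$ be an extension of totally real fields whose Galois closure is solvable over $F$, and let $m\ge1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\AI_{E/F}\Pi$ exists for every unitary cuspidal representation $\Pi$ of $\GL_m(\A_E)$.
\item $\BC_{E/F}\pi$ exists for every unitary cuspidal representation $\pi$ of $\GL_m(\A_F)$.
\end{enumerate}
\end{theorem}

By composing with the cyclic transfers of \cite{AC}, one may replace $E$ by any field reached from it through a tower of cyclic extensions. This includes CM fields.

\subsection{Cohomological probes}
To construct $\AI\Pi$ from the usual converse theorem, one needs the base change of all cuspidal representations of smaller rank. This is no easier than the original problem. Theorem~\ref{cv:main} instead uses twists of \emph{larger} rank, and needs only regular algebraic self-dual ones. Let $\widetilde E$ be the Galois closure of $E/F$, and consider the following statement.

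\begin{enumerate}[label=\textup{(BC)},leftmargin=*]
\item Let $\rho$ be a regular algebraic self-dual cuspidal representation of even rank over $F$, supercuspidal at some place that splits completely in $\widetilde E$. Then there is a cuspidal representation $\rho_E$ over $E$ whose Langlands parameter at every place is the restriction of that of $\rho$.
\end{enumerate}

\begin{theorem}[Transfer principle]\label{in:transfer}
Let $F$ be totally real and let $E/F$ be any finite extension satisfying \textup{(BC)}. Then $\AI_{E/F}\Pi$ exists for every unitary cuspidal representation $\Pi$ over $E$, of any rank.
\end{theorem}

In the setting of Theorem~\ref{in:main}, statement (BC) follows from known results on Galois representations.

\subsection{The mixed prime number theorem}
Once two representations have been induced to $\Q$, their mixed Euler product in the sense of \cite{Ye} is an ordinary Rankin--Selberg function. Corollary~\ref{mx:PNT} gives its continuation and prime number theorem for any two totally real or CM fields with solvable Galois closures over $\Q$. Neither field has to be Galois or to contain the other.

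\subsection{Earlier work}
Cyclic base change and induction are due to Langlands \cite{Lan80} and Arthur--Clozel \cite{AC}. They cover towers of cyclic extensions, and Clozel and Rajan \cite{CR} describe the image and fibres for solvable Galois extensions. For a general solvable extension one can ascend to $\widetilde E$ and descend to $E$, but this determines the Satake parameters at inert places only up to roots of unity.

For arbitrary cusp forms, the ambiguity had been removed in small degree and rank. Non-normal cubic extensions were treated by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS81}. Wang \cite{Wang} recently treated quartic extensions with group $A_4$, for induction of characters and base change on $\GL_2$ and $\GL_3$. For regular algebraic representations, Galois representations remove the ambiguity. This idea is due to Harris \cite{Har}, and we use it in the form given in \cite{BLGGT}. Dieulefait \cite{Die} proved base change of classical holomorphic newforms to all totally real fields. These arithmetic methods do not apply to general Maass forms.

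The standard converse theorems are those of Cogdell and Piatetski-Shapiro \cite{CPS}. The idea of proving a converse theorem with a Petersson or Kuznetsov formula is due to Venkatesh \cite{Ven}; see also \cite{BFL,BL}. Those works assume twists by characters and apply the trace formula on the target group. We apply it to the family of twists. Our zeta integrals are those of Gelbart and Piatetski-Shapiro \cite{GPSR}, with the local theory of Soudry \cite{Sou93,Sou00}. Isolating one orbit in a Poincar\'e series by shrinking a $p$-adic support is a familiar globalization device, as in \cite{PSP}.

\subsection{The converse theorem and rational points}
We average the functional equations of the twists with a Petersson kernel on $\SO_{2n+1}$. Each side becomes a sum indexed by rational isotropic $n$-planes. On the first side we arrange that a single plane $X$ dominates. Its contribution is a distribution on $X$ whose Fourier coefficients are the values of a Whittaker series on $\GL_n$ at rational points. On the second side we arrange that every plane is opposite to $X$. Each such plane affects the distribution only near one rational point. The distribution is therefore a sum of point masses, and a nonzero mass gives an automorphic form with the required Hecke eigenvalues.

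\subsection{Conventions}
Absolute values are normalized by the product formula, and $q_v$ is the size of the residue field. Vectors and matrices carry the maximum norm at every place. For $g\in\GL_n(F_S)$ we put $\|g\|=\prod_{v\in S}\max(\|g\|_v,\|g^{-1}\|_v)$. A subscript $S$ denotes the components in $S$, and a superscript $S$ those outside $S$. For a nonzero vector $\omega$ over $F$, let $\Ht(\omega)=\prod_v\|\omega\|_v$. We use the standard facts
\begin{equation}\label{in:heights}
\#\{x\in F^n:\Ht(1,x)\le Y\}\ll Y^{n+1},\qquad
\|x-x'\|_v\gg\frac1{\Ht(1,x)\Ht(1,x')}\quad(x\ne x').
\end{equation}
The continuation, functional equation, poles, vertical growth and nonvanishing on $\Re s\ge1$ of Rankin--Selberg functions are taken from \cite{JPSS83,JS,Sha,GS}. So are strong multiplicity one and the bound $q_v^{-1/2}<|\alpha|<q_v^{1/2}$ for the Satake parameters of a unitary cuspidal representation.

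\section{Cohomological probes and the converse theorem}\label{cv:section}
In Sections~\ref{cv:section}--\ref{af:section}, $F$ is totally real and $n\ge2$ is even. We fix a finite set $S$ of places which is \emph{large}: it contains the real places and the divisors of twice the discriminant, and the ring of $S$-integers is principal. With $\Oh=\prod_{v\notin S}\OO_v$, we have
\begin{equation}\label{cv:approx}
\GL_n(\A)=\GL_n(F)\,\GL_n(F_S)\,\GL_n(\Oh).
\end{equation}
The standard character $\psi$ of $F\backslash\A$ is unramified outside $S$. Haar measures outside $S$ give volume one to the integral points.

\subsection{The orthogonal groups}
Let $V=X\oplus Fe\oplus X^*$ be the split quadratic space in which $X=F^n$ and $X^*$ are isotropic and dual to each other, and $e$ is a unit vector orthogonal to both. Put $G=\SO(V)$, and let $H\simeq\SO_{2n}$ be the stabilizer of $e$. The stabilizer of $X$ is $P=MU$, with $M=\GL_n$. For $x\in X$ define $u(x)\in U$ by
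\[
u(x)e=e+x,\qquad u(x)y=y-(x,y)e-\tfrac12(x,y)x\quad(y\in X^*).
\]
Then $U=u(X)Z$, where $Z=U\cap H$. Let $N_n\subset M$ be the upper unipotent group, and put $N=N_nU$ and $N_H=N_nZ$. The generic character of $N$ is
\[
\psi(\nu\,u(x)z)=\psi(\nu_{12}+\dots+\nu_{n-1,n}+x_n)\qquad(\nu\in N_n,\ z\in Z).
\]

The simple roots $\alpha_1,\dots,\alpha_n$ of $G$ are coordinates on the diagonal torus $T\subset M$, and $\det=\prod_i\alpha_i^i$. The modulus characters of the two Borel subgroups satisfy $\delta_G=\delta_H|\det|$. Let $a(g)$ be the torus component in the Iwasawa decomposition of $g$, and put
\[
\Delta(g)=|\det a(g)|,\qquad
\langle g\rangle=\prod_v\prod_i\max\bigl(|\alpha_i(a(g))|_v,|\alpha_i(a(g))|_v^{-1}\bigr).
\]
If $\omega_X\in\wedge^nV$ is the wedge of the standard basis of $X$, then
\begin{equation}\label{cv:Delta}
\Delta(g)=\|g^{-1}\omega_X\|^{-1}
\end{equation}
at places outside $S$. At places in $S$ this holds up to bounded factors.

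\subsection{The family of probes}
A \emph{type} is a representation $\tau_S=\bigotimes_{v\in S}\tau_v$ of $G(F_S)$ of the following form. At a real place, $\tau_v$ is the generic discrete series with Harish-Chandra parameter $\lambda_{v,1}>\dots>\lambda_{v,n}>0$ in $\frac12+\mathbb Z$. At a finite place, $\tau_v$ is a generic supercuspidal representation whose lift to $\GL_{2n}$ is supercuspidal. These exist by \cite[Theorems 6.1 and 6.4]{JiS03}, applied to an irreducible symplectic parameter induced from the unramified extension of degree $2n$. The type is \emph{$\kappa$-regular} if every $\lambda_{v,n}$ and every $\lambda_{v,i}-\lambda_{v,i+1}$ is at least $\kappa$.

A \emph{probe} of type $\tau_S$ is a globally generic cuspidal representation $\tau=\tau_S\otimes\tau^S$ of $G(\A)$. By \cite{CKPSS,JiS04}, it has a lift $\tau^\sharp$ to $\GL_{2n}(\A)$ such that each $\tau_v^\sharp$ is the local lift of $\tau_v$. This lift is self-dual and regular algebraic. It is cuspidal because it has a supercuspidal component. By \cite{Car} every $\tau_v^\sharp$ is tempered, and hence so is every $\tau_v$.

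Let $A=(A_v)_{v\notin S}$ be semisimple classes in $\GL_n(\mathbb C)$ whose eigenvalues $\alpha$ satisfy
\begin{equation}\label{cv:bound}
q_v^{-1/2}<|\alpha|<q_v^{1/2}.
\end{equation}
The unramified principal series $\eta_v$ with class $A_v$ is then irreducible. We write $L^S(s,A\times\tau)$ and $\varepsilon^S(s,A\times\tau)$ for the products over all $v\notin S$ of the local factors of $\eta_v\times\tau_v^\sharp$. The places where $\tau$ is ramified are included.

\begin{theorem}[Converse theorem with cohomological twists]\label{cv:main}
There is $\kappa=\kappa(n)$ with the following property. Let $\tau_S$ be a $\kappa$-regular type and let $A$ satisfy \eqref{cv:bound}. Let $\Gamma(s)$ be holomorphic on $\Re s<0$, of polynomial growth in vertical strips. Suppose that, for every probe $\tau$ of type $\tau_S$, the function $L^S(s,A\times\tau)$ is entire, has polynomial growth in vertical strips, and satisfies
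\begin{equation}\label{cv:FE}
L^S(s,A\times\tau)=\Gamma(s)\,\varepsilon^S(s,A\times\tau)\,L^S(1-s,A^{-1}\times\tau)\qquad(\Re s<-1).
\end{equation}
Then some isobaric representation of $\GL_n(\A)$ has Satake class $A_v$ at almost all $v$.
\end{theorem}

The same function $\Gamma$ must serve for all probes, but its shape plays no role. We assume the hypotheses of the theorem until the end of Section~\ref{af:section}.

\subsection{The Petersson kernel}
\begin{lemma}\label{cv:kernel}
Let $D>0$, and let $\kappa$ be large in terms of $n$ and $D$. There is a Whittaker function $W_0$ of $\tau_S$, with $W_0(1)\ne0$ and $W_0(g)\ll\langle g\rangle^{-D}$, which has the following property. For every right translate $W_S$ of $W_0$ and every $\varphi\in C_c^\infty(G(\A^S))$, the function
\begin{equation}\label{cv:W}
\mathcal W(g)=\sum_{\gamma\in N(F)\backslash G(F)}\overline{W_S(\gamma)}\,\varphi_\gamma(g),\qquad
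\varphi_\gamma(g)=\int_{N(\A^S)}\varphi(\gamma^{-1}\nu g)\overline\psi(\nu)\,d\nu,
\end{equation}
on $G(\A^S)$ is a finite sum of Whittaker functions of representations $\tau^S$, with $\tau$ a probe of type $\tau_S$.
\end{lemma}
\begin{proof}
For large $\kappa$, the $K$-finite matrix coefficients at the real places decay faster than any prescribed power of the norm \cite{TV,Mil}. At the finite places of $S$ they have compact support. Since $\tau_S$ is generic and square integrable, uniqueness of Whittaker functionals gives
\begin{equation}\label{cv:Jacquet}
\int_{N(F_S)}(\tau_S(\nu)\xi,\xi')\,\overline\psi(\nu)\,d\nu=\Lambda(\xi)\overline{\Lambda(\xi')}
\end{equation}
with a nonzero Whittaker functional $\Lambda$; see \cite[Chapter 15]{Wal} and \cite[\S2]{LM}. Choose a $K$-finite $\xi$ with $\Lambda(\xi)\ne0$, and put $W_0(g)=\Lambda(\tau_S(g)\xi)$. The norm of $\nu a$ dominates fixed positive powers of the norms of $\nu\in N$ and $a\in T$. Hence \eqref{cv:Jacquet} gives the stated decay.

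Let $W_S(g)=W_0(gy)$, and form
\[
\Theta(g)=\sum_{\gamma\in G(F)}\bigl(\tau_S(\gamma^{-1}g_S)\xi,\tau_S(y)\xi\bigr)\,\varphi(\gamma^{-1}g^S).
\]
This converges absolutely to an automorphic form. It is cuspidal because of the supercuspidal places, and it generates a $\tau_S$-isotypic space. Thus it is a finite sum of vectors in cuspidal representations with component $\tau_S$. By unfolding and \eqref{cv:Jacquet}, its Whittaker coefficient is $W_0(g_S)\mathcal W(g^S)$. Only the globally generic summands contribute to this coefficient.
\end{proof}

\section{The functional equation as an identity of integrals}\label{fe:section}
\subsection{The local integrals}
Let $v\notin S$. Realize $\eta_v$ in its $\overline\psi$-Whittaker model, and let $W_v$ be the spherical vector with $W_v(1)=1$. Put
\[
I_v(s)=\operatorname{Ind}_{MZ}^{H}\bigl(\eta_v|\det|^{s-1/2}\bigr),
\]
with normalized induction, and define $\widetilde I_v(s)$ in the same way from $A_v^{-1}$. By evaluating Whittaker functions at the identity, we regard sections as scalar functions on $H(F_v)$. They satisfy $f(\nu h)=\overline\psi(\nu)f(h)$ for $\nu\in N_H$. For a Whittaker function $W$ of a generic $\tau_v$, set
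\[
\Psi_v(W,f)=\int_{N_H(F_v)\backslash H(F_v)}W(h)f(h)\,dh.
\]
We use two facts from \cite{GPSR,Sou93,Sou00,JiS04}; see also the summary in \cite[\S3]{Che}.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=*]
\item The integral continues to a rational function of $q_v^{-s}$. For normalized unramified data it equals $L(s,\eta_v\times\tau_v^\sharp)/L(2s,\wedge^2A_v)$.
\item There is an operator $M_v^*(s):I_v(s)\to\widetilde I_v(1-s)$, independent of $\tau_v$, such that
\[
\Psi_v(W,M_v^*(s)f)=\gamma(s,\eta_v\times\tau_v^\sharp,\psi_v)\,\Psi_v(W,f).
\]
It is the standard intertwining operator multiplied by a nonzero rational function of $q_v^{-s}$.
\end{enumerate}
No outer automorphism of $H$ appears in (R2) because $n$ is even.

\subsection{The choice of sections}
Fix a place $p\notin S$, with uniformizer $\varpi$, and write $q=q_p$. For $v\ne p$, let $f_{v,s}$ be $L(2s,\wedge^2A_v)$ times the normalized spherical section of $I_v(s)$. Define $\widetilde f_{v,s}$ similarly from $A_v^{-1}$. The section $M_v^*(s)f_{v,s}$ is spherical, so applying (R1) and (R2) to an unramified $\tau_v$ gives
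\begin{equation}\label{fe:dual}
M_v^*(s)f_{v,s}=\widetilde f_{v,1-s}.
\end{equation}

\begin{lemma}[A section on the open cell]\label{fe:cell}
There are sections $f_{p,s}$ and $\widetilde f_{p,s}$ satisfying \eqref{fe:dual}, and a nonzero Laurent polynomial $Q$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Both sections are fixed by an open subgroup independent of $s$, and their restrictions to $H(\OO_p)$ are Laurent polynomials in $q^s$.
\item $f_{p,s}(g)=Q(q^s)|\det g|^{s+n/2-1}W_p(g)$ for $g\in M(F_p)$.
\item If $\widetilde f_{p,s}(h)\ne0$, then $h^{-1}X=zX^*$ for some $z\in Z(\OO_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $n$ is even, some $w\in H(\OO_p)$ exchanges $X$ and $X^*$. Let $f'\in\widetilde I_p(1-s)$ be supported on $MZwZ(\OO_p)$, with a constant vector as its value on $wZ(\OO_p)$. Let $f\in I_p(s)$ be its image under the standard intertwining operator. The integral defining the value of $f$ at the identity is over $Z(\OO_p)$, so we can choose the constant vector to make that value $W_p$. The composite of the two standard operators is a nonzero rational scalar. Hence $M_p^*(s)f$ is a rational multiple of $f'$. Multiply $f$ and $M_p^*(s)f$ by a polynomial $Q(q^s)$ that clears the denominators of both.
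\end{proof}

Put $f_s=\prod_{v\notin S}f_{v,s}$, $\widetilde f_s=\prod_{v\notin S}\widetilde f_{v,s}$ and $W_A=\prod_{v\notin S}W_v$. By \eqref{cv:bound}, the Casselman--Shalika formula, and the asymptotics of Whittaker functions at $p$, there is $C_1=C_1(n)$ such that
\begin{equation}\label{fe:size}
|f_s(h)|+|\widetilde f_s(h)|\ll_\sigma\Delta(h)^\sigma\langle h\rangle^{C_1}\qquad(h\in H(\A^S),\ \Re s=\sigma\ge2).
\end{equation}
Let $\Psi$ denote the integral over $N_H(\A^S)\backslash H(\A^S)$.

\begin{proposition}\label{fe:identity}
Let $\mathcal W$ be as in \eqref{cv:W} and let $t\in H(F_p)$. Then $\Psi(\mathcal W,f_s(\cdot\,t))$ continues to an entire function of polynomial growth in vertical strips. For $\Re s<-1$ it equals $\Gamma(s)\Psi(\mathcal W,\widetilde f_{1-s}(\cdot\,t))$.
\end{proposition}
\begin{proof}
We move $t$ onto $\mathcal W$ and use linearity. It suffices to treat $t=1$ and a factorizable Whittaker function of a single probe $\tau$.

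Fix $v\notin S$ and let $W$ be its local component. Choose $\theta<1/2$ so that the eigenvalues of $A_v^{\pm1}$ have absolute value less than $q_v^\theta$. On the support of $W$, every $|\alpha_i(a)|$ is bounded. There $W$ is bounded by $\delta_G^{1/2}(a)$ up to logarithmic factors, since $\tau_v$ is tempered. A holomorphic section is $O(\delta_H^{1/2}(a)|\det a|^{\Re s-1/2-\theta})$ on the same set. Against the measure $\delta_H^{-1}(a)\,da$, the integrand is therefore $O(|\det a|^{\Re s-\theta})$ up to logarithmic factors. The factor $L(2s,\wedge^2A_v)$ is also holomorphic for $\Re s>\theta$. Thus $\Psi_v(W,f_{v,s})$ is holomorphic there, and so is $\Psi_v(W,\widetilde f_{v,s})$. At unramified places these bounds are uniform, so the global integrals converge absolutely for $\Re s\ge2$.

By (R2) and \eqref{fe:dual},
\begin{equation}\label{fe:local}
\varepsilon(s,\eta_v\times\tau_v^\sharp,\psi_v)\,\frac{\Psi_v(W,f_{v,s})}{L(s,\eta_v\times\tau_v^\sharp)}
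=\frac{\Psi_v(W,\widetilde f_{v,1-s})}{L(1-s,\widetilde\eta_v\times\tau_v^\sharp)}.
\end{equation}
The left side is holomorphic for $\Re s>\theta$, and the right side for $\Re s<1-\theta$. Hence both quotients are Laurent polynomials in $q_v^s$. They equal $1$ for almost all $v$ by (R1). So $\Psi(\mathcal W,f_s)$ is $L^S(s,A\times\tau)$ times a finite product of such polynomials. Now combine \eqref{fe:local} with \eqref{cv:FE}.
\end{proof}

No continuation of the global exterior-square product of $A$ has been used.

\section{An estimate away from rational points}\label{mi:section}
Let $\beta(s)=c_0e^{s^2}y_0^s$ with $c_0,y_0>0$, and put
\[
\mathcal V(y)=\frac1{2\pi i}\int_{(3)}\beta(s)\,Q(q^s)\,L^{S\cup\{p\}}(2s,\wedge^2A)\,y^{s+n/2-1}\,ds .
\]
Let $W_S$ be a right translate of $W_0$. For $\Phi\in C_c^\infty(X(\A^S))$ and $g\in\GL_n(\A)$ define
\begin{equation}\label{mi:seed}
w_\Phi(g)=\overline{W_S(g_S)}\;\mathcal V(|\det g_S|^{-1})\,W_A(g^S)\int_{X(\A^S)}\Phi\bigl((g^S)^{-1}x\bigr)\overline\psi(x_n)\,dx .
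\end{equation}
Then $w_\Phi(\nu g)=\overline\psi(\nu)w_\Phi(g)$ for $\nu\in N_n(\A)$, and we may form the Poincar\'e series
\[
\PP_\Phi(g)=\sum_{\gamma\in N_n(F)\backslash\GL_n(F)}w_\Phi(\gamma g).
\]
It satisfies
\begin{equation}\label{mi:covariance}
\PP_\Phi(\delta g\varkappa)=\PP_{\Phi(\varkappa^{-1}\cdot)}(g)\qquad(\delta\in\GL_n(F),\ \varkappa\in\GL_n(\Oh)).
\end{equation}
By \eqref{cv:approx}, it is enough to estimate it on $\GL_n(F_S)$.

\begin{proposition}[Concentration at rational points]\label{mi:main}
Let $\kappa$ be large in terms of $n$. Fix $\beta$, $W_S$, a compact set $\Omega\subset X(\A^S)$, an open ideal $\mathfrak m_0\subset\Oh$, and a set $\mathcal T$ consisting of $p$ and at most one other place outside $S$. Let $Y\ge2$. Let $\Phi$ be supported in $\Omega$, with $|\Phi|\le1$. Suppose that $\Phi$ is invariant under translation by every $x\in\mathfrak m_0\Oh^n$ with $\|x\|_v\le Y^{-4}$ for all $v\in\mathcal T$.
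\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $g\in\GL_n(F_S)$, the series $\PP_\Phi(g)$ converges absolutely and locally uniformly, and is $O(\|g\|^CY^C)$.
\item Suppose that the projection of $\operatorname{supp}\Phi$ to $\prod_{v\in\mathcal T}X(F_v)$ contains no point $x\in F^n$ with $\Ht(1,x)\le Y$. Then $\PP_\Phi(g)\ll\|g\|^CY^{-n-2}$.
\end{enumerate}
The constant $C$ and the implied constants are independent of $\Phi$, $Y$ and $g$.
\end{proposition}

\begin{proof}
We take $g=1$ until the last step. We may assume that $Y$ is large. Indeed, the invariance hypothesis persists when $Y$ increases, and (b) follows from (a) for bounded $Y$. The exponents $\sigma_0,D_0,C_2,C_3,C_4$ below depend only on $n$.

\emph{Step 1: the averaged functional equation.}
Let $k$ be the largest integer with $q^{(2n+1)k}\le Y$, and let $t\in M(F_p)$ be the scalar $\varpi^{-k}$. Choose an open ideal $\mathfrak m\subset\mathfrak m_0$ with
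\[
|\mathfrak m|_v\le Y^{-6}\quad(v\in\mathcal T),\qquad \mathrm N\mathfrak m\ll Y^{12}.
\]
Let $K\subset G(\Oh)$ be the principal congruence subgroup of level $\mathfrak m$. The elements of $t^{-1}K_pt$ lie within $Y^{-5}$ of the identity.

The function $\Phi$ is a combination, with coefficients at most one, of $O(\mathrm N\mathfrak m^n)$ indicator functions of cosets $x_0+\mathfrak m\Oh^n\subset\operatorname{supp}\Phi$. Let $\Phi_0$ be one of them. Put $b=u(x_0)$, and take $\varphi$ in \eqref{cv:W} to be the indicator function of $bK$.

By Lemma~\ref{fe:cell}(ii), $f_s(yt)=c(s)f_s(y)$ for $y\in M(\A^S)$, where $c(s)=(\det A_p)^{-k}q^{nk(s+n/2-1)}$. Define
\[
\mathbf f(h)=\frac1{2\pi i}\int_{(3)}\frac{\beta(s)}{c(s)}f_s(ht)\,ds,\qquad
\widetilde{\mathbf f}(h)=\frac1{2\pi i}\int_{(-2)}\frac{\beta(s)\Gamma(s)}{c(s)}\widetilde f_{1-s}(ht)\,ds .
\]
Both are right invariant under $K\cap H$, and $\mathbf f(y)=W_A(y)\mathcal V(|\det y|)$ for $y\in M(\A^S)$. Proposition~\ref{fe:identity} and a contour shift give $\Psi(\mathcal W,\mathbf f)=\Psi(\mathcal W,\widetilde{\mathbf f})$. That is,
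\begin{equation}\label{mi:identity}
\sum_{\gamma\in N(F)\backslash G(F)}\overline{W_S(\gamma)}\,\Psi(\varphi_\gamma,\mathbf f)
=\sum_{\gamma\in N(F)\backslash G(F)}\overline{W_S(\gamma)}\,\Psi(\varphi_\gamma,\widetilde{\mathbf f}).
\end{equation}
The next step justifies the interchange of sum and integral.

\emph{Step 2: a majorant.}
We claim that, for suitable $\sigma_0\ge3$, $D_0$ and $C_2$,
\begin{equation}\label{mi:majorant}
\sum_\gamma\langle\gamma_S\rangle^{-D_0}\int_{N_H(\A^S)\backslash H(\A^S)}|\varphi_\gamma(h)|\,\Delta(h)^{\sigma_0}\langle h\rangle^{C_1}\,dh\ll Y^{C_2}.
\end{equation}
If $\varphi_\gamma(h)\ne0$, then
\begin{equation}\label{mi:support}
\nu h=\gamma bk_0\qquad\text{for some }\nu\in N(\A^S),\ k_0\in K.
\end{equation}
Let $a=a(\gamma^Sb)$. These $h$ have torus component $a$, so they fill a set of measure at most $\delta_H(a)^{-1}$ in the quotient. The value $\varphi_\gamma(h)$ is the integral of $\overline\psi$ over a coset of an $N$-conjugate of $N\cap aKa^{-1}$. It is at most $\delta_G(a)$ in absolute value, and it vanishes unless $\alpha_i(a)\mathfrak m\subset\Oh$ for all $i$. Thus the left side of \eqref{mi:majorant} is at most $\sum_\gamma\Xi(\gamma b)$, where
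\[
\Xi(y)=\langle y_S\rangle^{-D_0}\,\Delta(y^S)^{\sigma_0+1}\langle y^S\rangle^{C_1}\prod_i\mathbf 1\bigl[\alpha_i(a(y^S))\mathfrak m\subset\Oh\bigr].
\]

Let $\mathcal U$ be the product of $G(\Oh)$ and a compact neighborhood of $1$ in $G(F_S)$. Right translation by $\mathcal U$ changes $\Xi$ by bounded factors. Since $b$ lies in a fixed compact set, the sets $\gamma b\,\mathcal U$ have bounded overlap in $N(F)\backslash G(\A)$. Therefore
\[
\sum_\gamma\Xi(\gamma b)\ll\int_{T(\A)}\Xi(a)\,\delta_G(a)^{-1}\,da.
\]
The part at $S$ converges if $D_0$ is large. Outside $S$, put $\mathfrak a_i=\alpha_i(a)\mathfrak m$. If $\sigma_0$ is large, the integrand is at most a fixed power of $\mathrm N\mathfrak m$ times $\prod_i\mathrm N\mathfrak a_i^{-2}$. Summing over the integral ideals $\mathfrak a_i$ proves \eqref{mi:majorant}.

Now let $B\ge0$, and move the two contours to $\Re s=\sigma_0+B$ and $\Re s=1-\sigma_0-B$. Right multiplication by $t$ changes each $|\alpha_i(a(h))|$ by at most a fixed power of $Y$. Hence \eqref{fe:size} gives
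\begin{equation}\label{mi:pointwise}
\begin{aligned}
|\mathbf f(h)|&\ll_B Y^{C_3}\Delta(h)^{\sigma_0}\langle h\rangle^{C_1}\bigl(q^{-nk}\Delta(ht)\bigr)^B,\\
|\widetilde{\mathbf f}(h)|&\ll_B Y^{C_3}\Delta(h)^{\sigma_0}\langle h\rangle^{C_1}\bigl(q^{nk}\Delta(ht)\bigr)^B,
\end{aligned}
\end{equation}
where $C_3$ does not depend on $B$. With $B=0$ and $D\ge D_0$, both sides of \eqref{mi:identity} converge absolutely and are $O(Y^{C_2+C_3})$.

\emph{Step 3: the terms with $\gamma\in P(F)$ on the left.}
These are represented by $\gamma\in N_n(F)\backslash M(F)$. Write $N=u(X)N_H$, unfold, and replace $h$ by $\gamma h$. This gives
\[
\Psi(\varphi_\gamma,\mathbf f)=\int_{X(\A^S)}\overline\psi(x_n)\int_{H(\A^S)}\varphi\bigl(u(\gamma^{-1}x)h\bigr)\,\mathbf f(\gamma h)\,dh\,dx .
\]
Apply the relation $b^{-1}u(x')h\in K$ to $e$. It forces $x'\in x_0+\mathfrak m\Oh^n$, and in that case its solutions $h$ form a coset $z(K\cap H)$ with $z\in Z(\A^S)$. On this coset $\mathbf f(\gamma h)=\mathbf f(\gamma)$. By the product formula for $\det\gamma$, these terms therefore sum to
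\begin{equation}\label{mi:mainterm}
\vol(K\cap H)\,\PP_{\Phi_0}(1).
\end{equation}
The volume is at least a fixed negative power of $Y$. Together with Step 2, this proves (a) at $g=1$.

\emph{Step 4: the other terms on the left.}
Put $\omega_\gamma=\gamma^{-1}\omega_X$. Grade $\wedge^nV$ by giving $X$, $e$ and $X^*$ the weights $1$, $0$ and $-1$. If $\gamma\notin P(F)$, the lowest weight $j$ occurring in $\omega_\gamma$ is at most $n-1$. Let $\zeta\in F^\times$ be a nonzero coordinate of that weight. The element $b^{-1}\in U$ does not change the lowest component, and $t^{-1}$ multiplies it by $\varpi^{kj}$.

For $h$ as in \eqref{mi:support}, we have $(ht)^{-1}\omega_X=(t^{-1}k_0^{-1}t)\,t^{-1}b^{-1}\omega_\gamma$, and $t^{-1}k_0t\in G(\Oh)$. By \eqref{cv:Delta} and the product formula for $\zeta$,
\begin{equation}\label{mi:left}
q^{-nk}\Delta(ht)\le q^{-(n-j)k}\prod_{v\notin S}|\zeta|_v^{-1}\le q^{-k}\|\omega_\gamma\|_S\ll q^{-k}\langle\gamma_S\rangle^n .
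\end{equation}

\emph{Step 5: the terms on the right.}
We have $\Delta(ht)\le q^{nk}\Delta(h)$. For $h$ as in \eqref{mi:support}, we also have $\Delta(h)\ll\|\omega_\gamma\|_S/\Ht(\omega_\gamma)$. So if $\Ht(\omega_\gamma)>Y$, then
\begin{equation}\label{mi:right}
q^{nk}\Delta(ht)\ll q^{2nk}Y^{-1}\|\omega_\gamma\|_S\ll q^{-k}\langle\gamma_S\rangle^n .
\end{equation}

We show that, under the hypothesis of (b), every term with $\Ht(\omega_\gamma)\le Y$ vanishes. Suppose that \eqref{mi:support} holds and $\widetilde{\mathbf f}(h)\ne0$. Put $X'=\gamma^{-1}X$. By Lemma~\ref{fe:cell}(iii), over $F_p$ we have
\[
X'=bk_0h^{-1}X=bt\,(t^{-1}k_0t)\,zX^*,\qquad z\in Z(\OO_p).
\]
The space $(t^{-1}k_0t)zX^*$ pairs perfectly with $X$, since it does so modulo $\varpi$. As $bt$ preserves $X$, the rational subspace $X'$ also pairs perfectly with $X$. Hence $X'=u_1X^*$ for some $u_1\in U(F)$. Write $u_1e=e+x_1$, with $x_1\in F^n$.

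Let $\omega_{X^*}$ be the wedge of the dual basis of $X^*$. The vector $u_1\omega_{X^*}$ is proportional to $\omega_\gamma$. Its coordinates include $1$ and, up to sign, all nonzero entries of $u_1$, among them those of $x_1$. The matrix $u_1^{-1}$ is the adjoint of $u_1$ and has the same entries. Therefore
\[
\Ht(1,x_1)\le Y,\qquad\|u_1^{-1}\|_v\le Y\quad\text{for all }v.
\]
Next, $bk_0e=\gamma^{-1}\nu e$ is orthogonal to $X'$. So the $X$-component of $u_1^{-1}bk_0e$ is zero. The $X$-component of $u_1^{-1}be$ is $x_0-x_1$. It follows that
\[
\|x_0-x_1\|_v\le\|u_1^{-1}\|_v\,\|b\|_v\,|\mathfrak m|_v\ll Y^{-5}\qquad(v\in\mathcal T).
\]
By the invariance of $\Phi$, the point $x_1$ lies in the projection of $\operatorname{supp}\Phi$. This contradicts the hypothesis of (b).

\emph{Step 6: choice of the parameters.}
Take $D=D_0+nB$ in Lemma~\ref{cv:kernel}. Insert \eqref{mi:left} and \eqref{mi:right} in \eqref{mi:pointwise}, and sum with \eqref{mi:majorant}. All terms of \eqref{mi:identity} other than \eqref{mi:mainterm} together contribute $O(Y^{C_2+C_3}q^{-kB})$. Divide by $\vol(K\cap H)$ and sum over the cosets. We obtain
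\[
\PP_\Phi(1)\ll Y^{C_4-B/(2n+1)},
\]
where $C_4$ does not depend on $B$. Choose $B=(2n+1)(C_4+n+2)$. This fixes $D$, and then $\kappa$, in terms of $n$.

For general $g\in\GL_n(F_S)$, replace $W_S$ by $W_S(\cdot\,g)$ and $\beta(s)$ by $\beta(s)|\det g|^{-s-n/2+1}$. This turns $\PP_\Phi(1)$ into $\PP_\Phi(g)$ and multiplies each majorant by at most a fixed power of $\|g\|$.
\end{proof}

\section{Construction of the automorphic form}\label{af:section}
\subsection{A nonzero point mass}
Let $\mathbf 1^p$ be the indicator function of $\prod_{v\notin S\cup\{p\}}\OO_v^n$.

\begin{lemma}\label{af:nonzero}
There are $\beta$, $W_S$ and $\Phi=\Phi_p\otimes\mathbf 1^p$ with $\PP_\Phi(1)\ne0$.
\end{lemma}
\begin{proof}
Take $W_S=W_0$. Since $\mathcal V$ is not identically zero, we can choose $y_0$ so that $\mathcal V(1)\ne0$. Let $\epsilon=(0,\dots,0,1)$. The integral in \eqref{mi:seed} is $|\det g^S|\widehat\Phi(\epsilon g^S)$. For $j\ge0$, let $\Phi^{(j)}$ be the function of the stated form whose Fourier transform at $p$ is the indicator function of $\epsilon+\varpi^j\OO_p^n$. Put $w=w_{\Phi^{(0)}}$, so that $|w_{\Phi^{(j)}}|\le|w|$. For $\nu\in N_n(\A)$, dominated convergence gives
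\[
\lim_{j\to\infty}\PP_{\Phi^{(j)}}(\nu)=\sum_{\substack{\gamma\in N_n(F)\backslash\GL_n(F)\\ \epsilon\gamma=\epsilon}}w(\gamma\nu).
\]
This is the usual Whittaker series on the mirabolic subgroup. Its integral against $\psi(\nu)$ over $N_n(F)\backslash N_n(\A)$ is $w(1)$, by orthogonality of characters applied one column at a time; see \cite{CPS}. As $w(1)\ne0$, some $\PP_{\Phi^{(j)}}(g)$ is nonzero. Decompose $g$ by \eqref{cv:approx}. Absorb its compact part into $\Phi$ by \eqref{mi:covariance}, and its part at $S$ into $W_S$ and $\beta$.
\end{proof}

Fix these data. For $x\in F^n$, let $\Phi_{x,j}$ be the product of $\mathbf 1^p$ and the indicator function of $x+\varpi^j\OO_p^n$. Put $Y_j=q^{j/3}$. By \eqref{in:heights}, for all large $j$,
\begin{equation}\label{af:separate}
\|x-x'\|_p>q^{-j}\qquad\text{whenever }x\ne x'\text{ and }\Ht(1,x),\Ht(1,x')\le Y_j .
\end{equation}

\begin{lemma}\label{af:mass}
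The limit $c_x=\lim_j\PP_{\Phi_{x,j}}(1)$ exists for every $x\in F^n$, and it is nonzero for some $x$.
\end{lemma}
\begin{proof}
Let $j$ be large and $\Ht(1,x)\le Y_j$. By \eqref{af:separate}, Proposition~\ref{mi:main}(b) applies to $\Phi_{x,j}-\Phi_{x,j+1}$, with $\mathcal T=\{p\}$ and $Y=Y_j$. Summing a geometric series shows that $c_x$ exists and that
\[
\PP_{\Phi_{x,j}}(1)=c_x+O(Y_j^{-n-2}),
\]
uniformly for $x$ in a compact subset of $F_p^n$. Now take $\Phi$ from Lemma~\ref{af:nonzero}. For large $j$, Proposition~\ref{mi:main}(b) also applies to a fixed multiple of
\[
\Phi-\sum_{\Ht(1,x)\le Y_j}\Phi_p(x)\,\Phi_{x,j}.
\]
The sum has $O(Y_j^{n+1})$ terms by \eqref{in:heights}. Hence
\[
\PP_\Phi(1)=\sum_{\Ht(1,x)\le Y_j}\Phi_p(x)\,c_x+O(Y_j^{-1}).
\]
The left side is nonzero and independent of $j$.
\end{proof}

\subsection{The Hecke eigenfunction}
Fix $x$ with $c_x\ne0$. Put $\Phi_j=\Phi_{x,j}(\cdot+x)$, whose component at $p$ is the indicator function of $\varpi^j\OO_p^n$. Passing from $\Phi_j$ to $\Phi_{x,j}$ multiplies the term of index $\gamma$ by $\overline\psi{}^S((\gamma x)_n)=\psi_S((\gamma x)_n)$. Replacing $W_S$ by $W_S(\cdot\,u(-x))$ has the same effect. We make this replacement, so that $\lim_j\PP_{\Phi_j}(1)=c_x$. Let $S'$ consist of $S$, the place $p$, and the places at which $x$ is not integral.

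\begin{proposition}\label{af:eigen}
The limit $\mathcal F(g)=\lim_j\PP_{\Phi_j}(g)$ defines a nonzero continuous function of moderate growth on $\GL_n(F)\backslash\GL_n(\A)$, fixed by an open subgroup at the finite places. For every $v\notin S'$, it is spherical at $v$ and is a Hecke eigenfunction with Satake class $A_v$.
\end{proposition}
\begin{proof}
For $\varkappa\in\GL_n(\Oh)$, the function $(\Phi_j-\Phi_{j+1})(\varkappa^{-1}\cdot)$ is supported on vectors of $p$-adic norm $q^{-j}$. By \eqref{af:separate}, no rational point of height at most $Y_j$ has that norm when $j$ is large. So \eqref{mi:covariance} and Proposition~\ref{mi:main} show that the limit exists locally uniformly, and that $\mathcal F(\delta g_S\varkappa)\ll\|g_S\|^C$. The invariance properties follow from \eqref{mi:seed}, and $\mathcal F(1)=c_x\ne0$.

Let $v\notin S'$, and let $\mu$ be in the spherical Hecke algebra at $v$, with Satake transform $\widehat\mu$. For $y\in\GL_n(F_v)$ put $\Phi_j^y=\Phi_j(y\,\cdot)$. In $w_{\Phi_j^y}(gy)$, only the factor $W_A$ depends on $y$. Hence
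\begin{equation}\label{af:Hecke}
\int\mu(y)\,\PP_{\Phi_j^y}(gy)\,dy=\widehat\mu(A_v)\,\PP_{\Phi_j}(g).
\end{equation}
The integral is a finite sum over cosets. For fixed $y$, the difference $\Phi_j^y-\Phi_j$ is supported on vectors that have norm at most $q^{-j}$ at $p$ and are nonzero at $v$. The first condition excludes every nonzero rational point of height at most $Y_j$, and the second excludes zero. Both conditions are preserved by $\GL_n(\Oh)$. Proposition~\ref{mi:main}(b), with $\mathcal T=\{p,v\}$, therefore gives $\PP_{\Phi_j^y}(gy)\to\mathcal F(gy)$. Let $j\to\infty$ in \eqref{af:Hecke}.
\end{proof}

\subsection{Passage to cuspidal data}
The function $\mathcal F$ need not be finite under the center of the enveloping algebra. The following adaptation of Langlands' argument \cite{Lan79} does not require this.

\begin{proof}[Proof of Theorem~\ref{cv:main}]
After convolution at the real places, we may assume that $\mathcal F$ is smooth and of uniform moderate growth. Let $R$ be a standard parabolic subgroup of $\GL_n$, possibly the whole group, that is minimal among those with nonzero constant term $\mathcal F_R$. Write its Levi subgroup as $M_R=\prod_{i=1}^r\GL_{n_i}$. For some $\varkappa$ in the maximal compact subgroup, trivial outside $S'$, the function
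\[
\phi(l)=\delta_R(l)^{-1/2}\mathcal F_R(l\varkappa)
\]
on $M_R(\A)=M_R(\A)^1\times\mathbb R_{>0}^r$ is nonzero and cuspidal. It decreases rapidly on each translate of $M_R(F)\backslash M_R(\A)^1$. So there is a cusp form $\phi'$, spherical outside $S'$ and lying in an irreducible representation $\rho_1\otimes\dots\otimes\rho_r$ trivial on $\mathbb R_{>0}^r$, such that
\[
J(a)=\int_{M_R(F)\backslash M_R(\A)^1}\phi(la)\overline{\phi'(l)}\,dl
\]
is a nonzero continuous function on $\mathbb R_{>0}^r$. We use the absolute determinants $a_1,\dots,a_r$ of the blocks as coordinates.

Fix $v\notin S'$, and let $z_i$ act on such functions by multiplying $a_i$ by $q_v^{-1}$. Compatibility of the Satake transform with constant terms gives
\begin{equation}\label{af:Satake}
\widehat\mu\bigl(z_1A_{\rho_1,v}\oplus\dots\oplus z_rA_{\rho_r,v}\bigr)J=\widehat\mu(A_v)J
\end{equation}
for every symmetric Laurent polynomial $\widehat\mu$. The ring $\mathbb C[z_1^{\pm1},\dots,z_r^{\pm1}]$ is finite over the ring of operators on the left. Hence the translates of $J$ by $(q_v^{\mathbb Z})^r$ span a finite-dimensional space.

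Apply this to two places of different residue characteristics. The translates of $J$ by a dense subgroup then span a finite-dimensional space. By continuity, this space is stable under all translations, so it contains a character $\prod_ia_i^{s_i}$. That character also satisfies \eqref{af:Satake} for every $v\notin S'$. Therefore $A_v$ is the Satake class of $\rho_1|\det|^{s_1}\boxplus\dots\boxplus\rho_r|\det|^{s_r}$.
\end{proof}

\section{Automorphic induction and base change}\label{ai:section}
\subsection{Unitarity and odd rank}
\begin{lemma}\label{ai:cleanup}
Let $A=(A_v)$ be semisimple classes of any fixed rank, with $|\det A_v|=1$ and
\begin{equation}\label{ai:L2}
\sum_v\sum_{k\ge1}\frac{|\tr A_v^k|^2}{k\,q_v^{ks}}<\infty\qquad(s>1).
\end{equation}
Suppose that the partial Euler products of $A$ are meromorphic at $s=1$ and do not vanish there. If either $A$ or $A\oplus1$ gives almost all Satake classes of an isobaric representation, then $A$ gives almost all Satake classes of an isobaric sum of unitary cuspidal representations.
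\end{lemma}
\begin{proof}
Condition \eqref{ai:L2} also holds for $A\oplus1$. In either case, write the given representation as $\boxplus_i\rho_i|\det|^{t_i}$, with $\rho_i$ unitary cuspidal of rank $n_i$ and $t_i$ real. After omitting finitely many places, the exponential of the corresponding series \eqref{ai:L2} is
\[
\prod_{i,j}L^{S}(s+t_i+t_j,\rho_i\times\widetilde\rho_j).
\]
This has a pole at $s=1-2\min_it_i$, so every $t_i\ge0$. The condition on determinants gives $\sum_in_it_i=0$. Thus every $t_i$ is zero. In the case of $A\oplus1$, the partial standard $L$-function has a pole at $1$. So some $\rho_i$ is the trivial character, and we remove it.
\end{proof}

\subsection{Induction}
\begin{proof}[Proof of Theorem~\ref{in:transfer}]
Let $S$ be a large set of places of $F$. We require that $E/F$ and $\Pi$ be unramified outside $S$, and that some finite place of $S$ split completely in $\widetilde E$. For $v\notin S$, let $A_v\in\GL_{dm}(\mathbb C)$ be the induced class prescribed by \eqref{in:def}. Its eigenvalues are the $f_w$th roots of those of the $A_{\Pi,w}$, so \eqref{cv:bound} holds.

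Suppose first that $n=dm$ is even. Fix a $\kappa(n)$-regular type, and let $\tau$ be a probe. Statement (BC) provides $\tau_E^\sharp$. Inductivity of local factors in unramified extensions gives
\[
L^S(s,A\times\tau)=L_E^S(s,\Pi\times\tau_E^\sharp),
\]
and the same identity for $\varepsilon$-factors and for the duals. The right side is entire, because $\tau_E^\sharp$ is cuspidal of rank $2n>m$, and it has polynomial growth in vertical strips. Its functional equation is \eqref{cv:FE}, with
\[
\Gamma(s)=\prod_{v\in S}\prod_{w\mid v}\gamma(s,\Pi_w\times\tau_{E,w}^\sharp,\psi_w).
\]
This function depends only on $\Pi$ and the type. It is holomorphic on $\Re s<0$ because the local representations are unitary and generic, and Stirling's formula gives the required growth. So Theorem~\ref{cv:main} applies to $A$.

If $dm$ is odd, take $n=dm+1$. The classes $A\oplus1$ introduce the further factor $L^S(s,\tau^\sharp)$, which has the same analytic properties. So Theorem~\ref{cv:main} applies to $A\oplus1$.

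Finally, Cauchy--Schwarz gives
\[
|\tr A_v^k|^2\le d\sum_{w\mid v,\ f_w\mid k}f_w\,|\tr A_{\Pi,w}^{k/f_w}|^2 .
\]
As in \cite[\S2]{Ye}, the series \eqref{ai:L2} is therefore at most $d\log L_E^S(s,\Pi\times\widetilde\Pi)$. The Euler product of $A$ is $L_E^S(s,\Pi)$, which does not vanish at $1$. Lemma~\ref{ai:cleanup} completes the proof.
\end{proof}

We now use two facts about Galois representations over totally real fields.
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=*]
\item A regular algebraic self-dual cuspidal representation has attached $\ell$-adic representations. Up to the usual Tate twist, they are compatible with the local Langlands correspondence at all finite places prime to $\ell$; see \cite{Car} and \cite[Theorem 2.1.1]{BLGGT}.
\item Let $K'/K$ be a solvable Galois extension of totally real fields. A polarized $\ell$-adic representation over $K$ whose restriction to $K'$ is irreducible and automorphic is itself automorphic \cite[Lemma 2.2.2]{BLGGT}.
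\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{in:main}\textup{(a)}]
We verify (BC). The field $\widetilde E$ is totally real. By \cite{AC}, $\rho$ has a base change $\rho_{\widetilde E}$, compatible at all places. It is cuspidal because of the split supercuspidal place. Let $\ell$ be prime to that place. By (G1), the $\ell$-adic representation of $\rho$ is irreducible on the decomposition group there, and hence over $\widetilde E$. Apply (G2) to $\widetilde E/E$ to obtain a cuspidal representation $\rho_E$. Using (G1) for two values of $\ell$ gives compatibility at all finite places. At the real places it holds because $\rho$ and $\rho_E$ have the same base change to $\widetilde E$, and these places split in $\widetilde E$.
\end{proof}

\subsection{Base change}
\begin{proof}[Proof of Theorem~\ref{in:main}\textup{(b)}]
We apply Theorem~\ref{cv:main} over $E$. Let $S_F$ be a large set of places of $F$, outside which $E/F$ and $\pi$ are unramified. We require that it contain a finite place that splits completely in $\widetilde E$, and that the set $S$ of places of $E$ above it be large. Put $A_w=A_{\pi,v}^{f_w}$ for $w\notin S$. Then \eqref{cv:bound} holds. Let $n$ be the even member of $\{m,m+1\}$. Choose a $\kappa(n)$-regular type over $E$ for which the sets $\{\lambda_{w,i}\}_i$ at distinct real places are disjoint.

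Let $\tau$ be a probe, and let $\Sigma=\AI_{E/F}\tau^\sharp$, which exists by part (a). We first determine $\Sigma$ at every place. By \cite{AC} and strong multiplicity one, $\Sigma_{\widetilde E}$ is the isobaric sum of the $d$ conjugates of $\tau_{\widetilde E}^\sharp$. These are cuspidal, because of the split supercuspidal place. They are distinct, because their components at a real place are distinct, and $\Gal(\widetilde E/F)$ permutes them transitively. The base change of a cuspidal constituent of $\Sigma$ is a Galois-stable subsum, and so is the whole sum. Hence $\Sigma$ is cuspidal.

Real places split in $\widetilde E$, so $\Sigma_v=\boxplus_{w\mid v}\tau_w^\sharp$ for real $v$. Thus $\Sigma$ is regular algebraic. It is self-dual by strong multiplicity one. By Chebotarev's theorem, its $\ell$-adic representations are induced from those of $\tau^\sharp$, up to the normalizing Tate twist. By (G1), its Langlands parameter at each finite place $v$ is the sum of the parameters induced from those of the $\tau_w^\sharp$, $w\mid v$.

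It follows that
\[
L^S(s,A\times\tau)=L_F^{S_F}(s,\pi\times\Sigma),
\]
with the same identity for $\varepsilon$-factors and for the duals. It also follows that the factor $\prod_{v\in S_F}\gamma(s,\pi_v\times\Sigma_v,\psi_v)$ is independent of the probe. The $L$-function is entire because $\Sigma$ is cuspidal of rank $2nd>m$. As in the proof of Theorem~\ref{in:transfer}, Theorem~\ref{cv:main} applies to $A$ if $m$ is even, and to $A\oplus1$ if $m$ is odd.

Since $\sum_{w\mid v}f_w=d$, the series \eqref{ai:L2} is at most $d\log L_F^{S_F}(s,\pi\times\widetilde\pi)$. Apart from finitely many factors, the Euler product of $A$ is $L_F(s,\pi\times\AI_{E/F}\mathbf 1)$. This does not vanish at $1$. Lemma~\ref{ai:cleanup} completes the proof.
\end{proof}

\section{Mixed Euler products and further questions}\label{mx:section}
\subsection{Two unrelated fields}
For a representation $\Pi$ over a number field, and an unramified rational prime $p$, the coefficients grouped by absolute norm are
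\[
b_\Pi(p^k)=\sum_{w\mid p,\ f_w\mid k}f_w\tr A_{\Pi,w}^{k/f_w}.
\]

\begin{corollary}[Mixed prime number theorem]\label{mx:PNT}
Let each of $E$ and $F$ be totally real or CM, with solvable Galois closure over $\Q$. Let $\Pi$ and $\pi$ be unitary cuspidal representations over $E$ and $F$, of any ranks. Write their inductions to $\Q$ as $\boxplus_i\rho_i$ and $\boxplus_j\rho_j'$, with cuspidal summands. For a sufficiently large finite set $S$ of primes and $\Re s>1$,
\begin{equation}\label{mx:K}
\sum_{p\notin S}\sum_{k\ge1}\frac{(\log p)\,b_\Pi(p^k)\overline{b_\pi(p^k)}}{p^{ks}}
=-\frac d{ds}\log\prod_{i,j}L^S(s,\rho_i\times\widetilde\rho_j').
\end{equation}
Moreover, for every $B>0$,
\begin{equation}\label{mx:sum}
\sum_{p^k\le x,\ p\notin S}(\log p)\,b_\Pi(p^k)\overline{b_\pi(p^k)}
=\sum_{\substack{i,j,\ t\in\mathbb R\\ \rho_j'\simeq\rho_i|\det|^{\mathrm it}}}\frac{x^{1+\mathrm it}}{1+\mathrm it}+O_{\Pi,\pi,B}\Bigl(\frac x{(\log x)^B}\Bigr).
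\end{equation}
\end{corollary}
\begin{proof}
The inductions exist by Theorem~\ref{in:main}(a), preceded by a quadratic induction in the CM case. By \eqref{in:def}, $b_\Pi(p^k)=\tr A_{\AI\Pi,p}^k$, which gives \eqref{mx:K}. Apply the prime number theorem of Harcos and Thorner \cite{HT} to each pair $(\rho_i,\rho_j')$. The omitted Euler factors contribute $O(x^{\vartheta})$ for some $\vartheta<1$.
\end{proof}

When no term with $t\ne0$ occurs, \eqref{mx:sum} is the hypothesis of the pair and raw correlation formulas in \cite[\S\S5,7]{Ye}. The residue of \eqref{mx:K} at $1$ is the leading coefficient of the mixed zero covariance there. It counts the common cuspidal constituents of the two inductions, with multiplicity. For $\pi=\Pi$, it equals one exactly when $\AI_{E/\Q}\Pi$ is cuspidal.

\subsection{Nonsolvable extensions}
Solvability entered the proof of Theorem~\ref{in:main}(a) only through (BC). This gives a conditional statement about even Artin representations, including the even icosahedral ones.

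\begin{corollary}\label{mx:Artin}
Let $F$ be totally real, and assume \textup{(BC)} for every totally real extension of $F$. Then every irreducible Artin representation $r$ over $F$ on which the complex conjugations act by scalars is automorphic.
\end{corollary}
\begin{proof}
Every field between $F$ and the splitting field of $r$ has degree at most two over a totally real extension of $F$. By Brauer's theorem, quadratic induction and Theorem~\ref{in:transfer}, the Frobenius classes of $r$ agree almost everywhere with those of a virtual sum $\sum_jm_j\rho_j$ of distinct unitary cuspidal representations. The function $L^S(s,r\otimes\overline r)$ has a simple pole at $1$, so $\sum_jm_j^2=1$. The single nonzero coefficient is $+1$ because $r$ has positive dimension.
\end{proof}

\subsection{What remains open}
The following questions are not settled here.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
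\item We do not prove (BC) for nonsolvable extensions, so Corollary~\ref{mx:Artin} is conditional. Its hypothesis concerns only regular polarizable representations, which is the setting of the automorphy lifting theorems.
\item For a solvable field $E$ of general signature, the descent (G2) is unavailable. Theorem~\ref{in:transfer} would still apply once (BC) is known for $E$.
\item The transfers in Theorem~\ref{in:main} are identified at almost all places. We have not addressed compatibility at the remaining places for general $\Pi$ and $\pi$.
\end{enumerate}

\end{document}
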